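# Semisimple quantum cohomology converges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gromov–Witten potential of a smooth projective variety converges whenever its formal big quantum cohomology is generically semisimple. We also prove that a blow-up has convergent quantum cohomology if and only if the original variety and the centre do. Hence convergence is a birational invariant in dimension at most four.

## 1. Introduction

Let $X$ be a smooth complex projective variety with an ample class $\omega$. Let $H_X$ be its even cohomology, with homogeneous basis $\phi_1,\dots,\phi_n$. Curve classes are taken modulo torsion. We call $X$ *convergent* if there is a constant $c$ such that, for all $k,d,a_1,\dots,a_k$,
$$|\langle\phi_{a_1},\dots,\phi_{a_k}\rangle_{0,k,d}|\le k!\,c^{\,k+\omega\cdot d}.\tag{1.1}$$
This says that big quantum cohomology converges near the large-radius limit. It is conjectured that every $X$ is convergent [KM, §4.3], [CK, Conjecture 8.1.2].

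### Previous results

Convergence is known for several classes of varieties:

- toric varieties, and Fano varieties with divisor-generated cohomology (Iritani [I1]);
- complete intersections, with insertions from the ambient projective space (Zinger [Z]);
- split toric bundles over a convergent base (Koto [Ko]);
- flag varieties $G/P$ (Li, Liu, Yu and Zhang [LLYZ]);
- GKM manifolds, also equivariantly (Milanov [Mi], Iritani [I3]).

For arbitrary $X$, McLean [Mc] proved bounds that are weaker than (1.1).

The best criterion in terms of semisimplicity is Cotti's [C1, C2]: a formal Frobenius manifold or flat F-manifold with Euler field converges if it is semisimple *at the origin*. This covers Fano varieties with semisimple small quantum cohomology. But the large-radius limit is never a semisimple point when $\dim X>0$, and the small product need not be semisimple when the big one is. Accordingly, convergence has remained a separate hypothesis in the semisimple theory, for example in [CI] and [HKLS].

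### New results

Generic semisimplicity is meant in the formal sense: the algebra is semisimple over the fraction field of the ring of formal power series.

**Theorem A.** *If the big quantum cohomology of $X$ is generically semisimple, then $X$ is convergent. Likewise, every generically semisimple formal Frobenius manifold or flat F-manifold over $\mathbb C$ with an Euler field is convergent.*

No positivity, group action or mirror theorem is assumed. Coates and Iritani [CI, Theorem 1.1] showed that formal semisimplicity and genus-zero convergence together imply that the descendant potential of each genus converges on an infinite-dimensional polydisc. They call this NF-convergence. Theorem A removes their second hypothesis.

**Corollary.** *If the big quantum cohomology of $X$ is generically semisimple, its descendant potentials are NF-convergent in every genus.*

The next two results need no semisimplicity.

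**Theorem B.** *The blow-up of $X$ along a smooth subvariety $Z$ of codimension at least two is convergent if and only if $X$ and $Z$ are convergent. A projective bundle $\mathbb P(V)\to X$, split or not, is convergent if and only if $X$ is.*

**Theorem C.** *Convergence is a birational invariant of smooth projective varieties of dimension at most four. In particular, all rational varieties in these dimensions are convergent. So are all smooth cubic fourfolds, primitive insertions included.*

We do not prove the conjecture for arbitrary $X$.

### Method

The starting point is an idea of David and Hertling [DH]. They encode Frobenius manifolds and flat F-manifolds by meromorphic connections. They show that a formal isomorphism between two *holomorphic* connections of this kind converges once it converges over one point, and that a regular singularity guarantees this [DH, Theorem 5.6, Corollary 5.7]. We prove two nonlinear versions, in which the connection itself is only formal.

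For Theorem A, we restrict the flatness equations to a line. Semisimplicity turns them into a singular nonlinear ODE. The main point is that its linearisation is always regular singular, however badly the eigenvalues of the Euler field collide. This forces convergence (§§2–4).

For Theorem B, we show that a Gevrey bound over one point is enough to transfer convergence from one connection to another (§6).

We use the cyclic vector lemma, Fuchs's criterion and the Hukuhara–Levelt–Turrittin theorem; see [PS, Chapters 2–3].

## 2. Regularity in isomonodromic families

Let $K=\mathbb C((s))$, let $\bar K$ be the field of Puiseux series, and let $\theta=s\partial_s$. In this section $|\cdot|$ is the $s$-adic absolute value, with $|s|<1$. The norm of a matrix is the maximum over its entries. A connection over $K$ is *regular* if it preserves a $\mathbb C[[s]]$-lattice. Regularity passes to subobjects, quotients and extensions.

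For $a\in\bar K$ and $r\in\mathbb R$, the Gauss norm of $f=c\prod_\beta(\lambda-\beta)^{n_\beta}\in\bar K(\lambda)$ is
$$|f|_{a,r}=|c|\prod_\beta\max(|s|^r,|a-\beta|)^{n_\beta}.\tag{2.1}$$
It depends only on $r$ and the disc $|\lambda-a|\le|s|^r$.

**Proposition 2.1.** *Let $A,P\in M_N(K(\lambda))$, and suppose that $\nabla_\lambda=\partial_\lambda+A$ and $\nabla_\theta=\theta+P$ commute. Assume that*

1. *$A$ has only simple poles in $\bar K$ and vanishes at $\lambda=\infty$;*
2. *$|P|_{0,r}\le1$ for some $r\in\mathbb Q$;*
3. *$P$ has no pole at $\lambda=0$.*

*Then $\theta+P|_{\lambda=0}$ is regular.*

This is a formal analogue of Deligne's regularity criterion [D]. The use of Gauss norms follows the valuative approach to irregularity of Katz, André and Kedlaya (see [Ke]).

### Rescaling a disc

Let $k$ be an algebraic closure of $\mathbb C(x)$ and let $\mathbb F=\bigcup_m k((s^{1/m}))$. This field has commuting derivations $\partial_x$ and $\delta=s\partial_s$, where $\delta$ is $k$-linear. For $|f|\le1$, write $\bar f\in k$ for the reduction of $f$.

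For $a\in\bar K$ and $r\in\mathbb Q$, the substitution $\lambda=a+s^rx$ embeds $\bar K(\lambda)$ in $\mathbb F$ and induces the norm $|\cdot|_{a,r}$. In these coordinates our connection is given by the commuting operators
$$\nabla_x=s^r\nabla_\lambda,\qquad \nabla_\delta=\nabla_\theta+\bigl(\theta a+r(\lambda-a)\bigr)\nabla_\lambda .$$

Let $f\ne0$, choose $h\in\bar K$ with $|h|=|f|_{a,r}$, and put $g=\overline{f/h}\in\mathbb C(x)$. For $x_0\in\mathbb C$ and small $\epsilon>0$, formula (2.1) gives
$$|f|_{a+s^rx_0,\,r+\epsilon}=|h|\,|s|^{\epsilon\operatorname{ord}_{x_0}g},\qquad |f|_{a,\,r-\epsilon}=|h|\,|s|^{-\epsilon\deg g}.\tag{2.2}$$

The next two lemmas are standard. We include their proofs.

**Lemma 2.2.** *Let $D$ be a derivation of $\mathbb F$ with $|Df|\le|f|$ for all $f$. Let $\nabla$ be a $D$-connection on $\mathbb F^N$ with a cyclic vector $v$, and write $\nabla^Nv+\sum_{i=1}^N f_i\nabla^{N-i}v=0$. Suppose that in some basis the matrix of $\nabla$ is $\operatorname{diag}(g_j)$ plus a matrix of norm at most $1$. Then*
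$$\max_i(1,|f_i|^{1/i})=\max_j(1,|g_j|).$$
*If this number equals $|h|>1$, then*
$$y^N+\sum_i\overline{f_i/h^i}\;y^{N-i}=\prod_j\bigl(y-\overline{g_j/h}\bigr).\tag{2.3}$$

*Proof.* Let $|h|$ be the larger of the two maxima. We may assume $|h|>1$.

Suppose that $M$ and $M'=T^{-1}MT+T^{-1}DT$ are two matrices of $\nabla$, both of norm at most $|h|$. We claim that $\overline{M/h}$ and $\overline{M'/h}$ have the same characteristic polynomial. By Smith normal form, it suffices to treat $T$ invertible over the valuation ring, and $T$ diagonal. In both cases $|T^{-1}DT|\le1$, so $T^{-1}(M/h)T$ is integral and reduces to $\overline{M'/h}$. This proves the claim.

In the basis $h^{-j}\nabla^jv$, $0\le j<N$, the matrix $\overline{M/h}$ is the companion matrix of the left side of (2.3). Comparing with the given basis proves (2.3). One side differs from $y^N$, so both do, and the two maxima agree. ∎

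**Lemma 2.3.** *For commuting connections $\nabla_\delta,\nabla_x$ on $\mathbb F^N$, there is a basis in which their matrices are $\operatorname{diag}(\delta p_j)$ and $\operatorname{diag}(\partial_xp_j)$, up to adding matrices over $k$. Here each $p_j$ is a finite $k$-linear combination of negative powers of $s$.*

*Proof.* By the Hukuhara–Levelt–Turrittin theorem, $\mathbb F^N=\bigoplus\mathbb F\otimes_kV_{p,\alpha}$, where $L=\nabla_\delta-\delta p-\alpha$ acts nilpotently on the $k$-space $V_{p,\alpha}$. Here $p$ has the stated form, and $\alpha$ runs through representatives of $k/\mathbb Q$.

For $(p',\alpha')\neq(p,\alpha)$, the operator $\delta+\delta(p'-p)+\alpha'-\alpha$ is injective on $\mathbb F$, as one sees from leading terms. Every positive power of $\delta$ has kernel $k$. Hence $V_{p,\alpha}$ consists of all vectors killed by a power of $L$.

Put $L'=\nabla_x-\partial_xp$. Then $[L',L]=-\partial_x\alpha$ commutes with $L$. So $L^jv=0$ implies $L^{j+1}L'v=0$, and $L'$ preserves $V_{p,\alpha}$. Take a union of $k$-bases of these spaces. ∎

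### Proof of Proposition 2.1

**Step 1. For every $a\in\bar K$ and $r\in\mathbb Q$, the $p_j$ are independent of $x$.**

Choose a cyclic vector for $\nabla_\lambda$ over $K(\lambda)$, with coefficients $f_i$ as in Lemma 2.2. By assumption 1 and Fuchs's criterion, $f_i$ has poles of order at most $i$, and $\deg f_i\le-i$. The corresponding coefficients for $\nabla_x$ are $s^{ri}f_i$. Set
$$m(a,r)=\max_i|s|^r|f_i|_{a,r}^{1/i}.$$
By Lemmas 2.2 and 2.3, it suffices to prove $m\le1$ everywhere.

First, $m$ attains its maximum. Let $S$ be a finite nonempty set containing the zeros and poles of the nonzero $f_i$. If a disc misses $S$, enlarging it until it meets $S$ does not decrease $m$. So we may take $a\in S$. For $f_i\ne0$, the function $r\mapsto\log(|s|^{ri}|f_i|_{a,r})$ is continuous and piecewise linear, with finitely many rational breakpoints. The Fuchs bounds make it bounded above as $r\to\pm\infty$. So its maximum is attained at a rational $r$.

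Suppose that the maximum of $m$, attained at $(a,r)$, is $|h|>1$, with $h=s^{-\kappa}$. The functions $g_i=\overline{s^{ri}f_i/h^i}\in\mathbb C(x)$ are not all zero. By (2.2) and maximality,
$$\operatorname{ord}_{x_0}g_i\ge-i\quad(x_0\in\mathbb C),\qquad \deg g_i\le-i.$$
Therefore every root $y(x)$ of $y^N+\sum g_iy^{N-i}$, viewed as a complex algebraic function, is $O((x-x_0)^{-1})$ near each $x_0$ and $O(x^{-1})$ near infinity. Thus $y\,dx$ has at most simple poles on any compact Riemann surface on which $x$ and $y$ are meromorphic.

On the other hand, Lemma 2.3 and (2.3) give $y=\partial_x\psi$, where $\psi\in k$ is the coefficient of $s^{-\kappa}$ in some $p_j$. A pole of $\psi$ would give a pole of $d\psi$ of order at least two. So the algebraic function $\psi$ is constant, and $y=0$. Hence all $g_i$ vanish, a contradiction.

**Step 2. The connection $\nabla_\theta$ has an integral matrix on every disc centred at $0$.**

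Choose a cyclic vector for $\nabla_\theta$ over $K(\lambda)$, with coefficients $b_i$. Put
$$\sigma(r)=\max_i\bigl(1,|b_i|_{0,r}^{1/i}\bigr).$$
The function $\log\sigma$ is continuous and piecewise linear. Suppose it is not constant. Then on some open interval it has nonzero slope, and $\sigma=|b_i|_{0,r}^{1/i}>1$ for a fixed $i$. Take a rational $r$ in this interval, and $h=s^{-\kappa}$ with $|h|=\sigma(r)$.

Since $a=0$, we have $\nabla_\theta=\nabla_\delta-rx\nabla_x$. By Step 1, its matrix in the basis of Lemma 2.3 is $\operatorname{diag}(\delta p_j)$ plus a matrix over $k$, and $\delta p_j$ is independent of $x$. By (2.3), $\overline{b_i/h^i}$ is a nonzero constant. By (2.2) the slope is zero, a contradiction.

So $\sigma$ is constant. Assumption 2 and Lemma 2.2 give $\sigma\equiv1$. Thus the companion matrix of $\nabla_\theta$ has norm at most $1$ for every $r$.

**Step 3. Specialisation.**

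Take $r$ so large that $P$ has no pole in $|\lambda|\le|s|^r$. Put $P_0=1$ and $P_{j+1}=\theta P_j+PP_j$. The columns of $P_j$ are the images of the standard basis under $\nabla_\theta^j$. By Step 2, $|P_j|_{0,r}$ is bounded in $j$.

No $P_j$ has a pole in the disc, so (2.1) gives $|P_j(0)|\le|P_j|_{0,r}$. The columns of all the $P_j(0)$ therefore span a lattice in $K^N$. This lattice is stable under $\theta+P(0)$. ∎

## 3. Convergence along a line

The following is a form of the Maillet–Malgrange theorem [Ma].

**Lemma 3.1.** *Let $\hat y\in\mathbb C[[s]]^N$ solve $\theta y=F(s,y)$, where $F$ is rational and its denominator is nonzero at $(s,\hat y)$. Put $J=\partial_yF(s,\hat y)$. If $\theta-J$ is regular, then $\hat y$ converges.*

*Proof.* Scale and truncate a basis of a stable lattice. This gives a polynomial matrix $T\in GL_N(K)$ such that $R=T^{-1}(JT-\theta T)$ has no pole.

Let $y_M$ be the truncation of $\hat y$ modulo $s^{2M}$, and let $\nu$ be the order of the denominator of $F$ at $\hat y$. For $M>\nu$, the function $s^\nu F(s,y_M+s^{\nu+1}w)$ is holomorphic near $(s,w)=(0,0)$. Substituting $y=y_M+s^MTw$ gives
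$$\theta w=s^{-M}T^{-1}\bigl(F(s,y_M+s^MTw)-\theta y_M\bigr)-(M+T^{-1}\theta T)w.$$
Expand the right side in $w$. The constant and nonlinear parts are divisible by $s^{M-c}$, and the linear part is $(R-M+O(s^{2M-c}))w$, with $c$ independent of $M$. So for large $M$ the equation reads
$$(\theta+M-R(0))w=s\,g(s,w),$$
with $g$ holomorphic near the origin, and our solution $\hat w$ vanishes at $s=0$.

For large $M$ we also have $\|(d+M-R(0))^{-1}\|\le1$ for all $d\ge1$. Hence $\hat w$ is majorised by the solution of $W=s\,g^+(s,W,\dots,W)$, where $g^+$ is a convergent majorant of the components of $g$. This solution converges by the implicit function theorem. ∎

**Theorem 3.2.** *Let $\mu\in M_n(\mathbb C)$, $e\in\mathbb C^n$ and $v\in\mathbb C[s]^n$. Suppose that $U,C\in M_n(\mathbb C[[s]])$ satisfy*
$$[C,U]=0,\qquad \theta U=C+[C,\mu],\qquad Ce=v.$$
*Assume that $U$ has $n$ distinct eigenvalues in $\bar K$, and that $e$ is a cyclic vector for $U$ over $K$. Then $U$ converges.*

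*Proof.* **The equation.** If $e$ is cyclic for a matrix $V$, then
$$\Gamma(V,w)=(w,Vw,\dots,V^{n-1}w)\,(e,Ve,\dots,V^{n-1}e)^{-1}$$
is the unique matrix that commutes with $V$ and sends $e$ to $w$. It is a polynomial in $V$.

On $\mathfrak g=M_n(K)$ define the operators
$$u=\operatorname{ad}U,\qquad \gamma=\operatorname{ad}C,\qquad B=1-\operatorname{ad}\mu .$$
The hypotheses give
$$[u,\gamma]=0,\qquad \theta u=\gamma-\gamma B+B\gamma,\tag{3.1}$$
and $U$ solves the rational equation $\theta U=B\,\Gamma(U,v)$.

The linearisation of this equation is $\mathcal L=\theta-BY$, where $Y$ is the differential of $\Gamma(\cdot,v)$ at $U$. For $W\in\mathfrak g$, the matrix $Y(W)$ is uniquely determined by
$$u\,Y(W)=\gamma W,\qquad Y(W)e=0.\tag{3.2}$$
By Lemma 3.1, it suffices to prove that $\mathcal L$ is regular.

**An auxiliary connection.** We use the analogue, for the adjoint representation, of Dubrovin's second structure connection. Put
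$$G=(u+\lambda)^{-1},\qquad A=-BG,\qquad P=-BG\gamma .$$
Since $G$ commutes with $\gamma$, equation (3.1) gives
$$\theta A-\partial_\lambda P+[P,A]=BG\,(\theta u-\gamma+\gamma B-B\gamma)\,G=0 .$$

We check the assumptions of Proposition 2.1. Over $\bar K$, write $U=\operatorname{diag}(u_i)$ and $C=\operatorname{diag}(c_i)$. The operator $u$ is diagonalisable, which gives assumption 1. The operators $u$ and $\gamma$ have entries in $\mathbb C[[s]]$, so assumption 2 holds for $r<0$. Finally, $G\gamma$ acts on the $(i,j)$ matrix unit by
$$\frac{c_i-c_j}{u_i-u_j+\lambda}.$$
This is zero for $i=j$ and has no pole at $\lambda=0$ for $i\ne j$, which gives assumption 3.

Therefore $\mathcal L_0=\theta-BY_0$ is regular, where $Y_0=(G\gamma)|_{\lambda=0}$.

**Comparison.** Since $uY_0=\gamma=uY$, the operator $\mathcal L-\mathcal L_0$ takes values in $\mathfrak b=B(\ker u)$.

The space $\ker u$ is spanned by the matrices $Z=\Gamma(U,w)$ with constant $w\in\mathbb C^n$. These satisfy $\gamma Z=0$ and $(\theta Z)e=0$. Differentiating $uZ=0$ and using (3.1) gives $u(\theta Z)=\gamma BZ$. By (3.2), $Y(BZ)=\theta Z$, so
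$$\mathcal L(BZ)=0 .$$
Thus $\mathfrak b$ is spanned by horizontal vectors and is a regular subconnection for $\mathcal L$. It is then also stable under $\mathcal L_0$, and $\mathcal L=\mathcal L_0$ on $\mathfrak g/\mathfrak b$. So $\mathcal L$ is an extension of regular connections, and is regular. ∎

## 4. Several variables

We use the following elementary estimate.

**(P)** Fix a nonempty open set $\Omega$. There is $c$ such that every Laurent polynomial $f$ of degree at most $D$, with $D\ge1$, has all coefficients bounded by $c^D\sup_\Omega|f|$.

To see this, multiply by a monomial, apply Cauchy's inequalities on a polydisc in $\Omega$, and re-expand at the origin.

**Lemma 4.1** (classical). *If $f\in\mathbb C[[y_1,\dots,y_m]]$ and $f(sb)\in\mathbb C\{s\}$ for all $b$ in a nonempty open set, then $f$ converges.*

*Proof.* Let $f_d$ be the homogeneous parts of $f$. By Baire's theorem, one of the closed sets $\{b:|f_d(b)|\le j^d\text{ for all }d\ge1\}$, $j\in\mathbb N$, has an interior point. Apply (P). ∎

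Let $H$ be a vector space with basis $\phi_1,\dots,\phi_n$. Fix $e,\phi_0\in H$ and $\mu\in\operatorname{End}H$. On $\mathbb C[[Q,t_1,\dots,t_n]]$, put $D_0=Q\partial_Q$ and $D_a=\partial/\partial t_a$ for $a\ge1$.

**Theorem 4.2.** *Let $U,C_0,\dots,C_n\in\operatorname{End}(H)[[Q,t]]$ commute pairwise and satisfy*
$$C_ae=\phi_a,\qquad D_aU=C_a+[C_a,\mu]\qquad(0\le a\le n).\tag{4.1}$$
*Suppose that $C_1,\dots,C_n$ are diagonalisable over an algebraic closure of the fraction field of $\mathbb C[[Q,t]]$. Then $U$ and all the $C_a$ converge.*

*Proof.* Work in a common eigenbasis. The vectors $C_1e,\dots,C_ne$ form a basis. So $C_1,\dots,C_n$ span all diagonal matrices, and no coordinate of $e$ vanishes. Hence $U=\operatorname{diag}(u_i)$.

A commutator with a diagonal matrix has zero diagonal, and the change of basis adds to $D_aU$ only a commutator with $U$. So (4.1) gives $D_au_i=(C_a)_{ii}$. The Jacobian $(D_au_i)_{a\ge1}$ is therefore invertible, and the $u_i$ are distinct. Thus
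$$\Delta=\operatorname{disc}(U)\cdot\det(e,Ue,\dots,U^{n-1}e)\neq0 .$$

Take $b=(b_0,\dots,b_n)$ at which the lowest homogeneous part of $\Delta$ is nonzero, and restrict to the line $(Q,t)=sb$. Theorem 3.2 applies with
$$C=C_0+s\sum_{a\ge1}b_aC_a,\qquad v=\phi_0+s\sum_{a\ge1} b_a\phi_a .$$
So $U(sb)$ converges, and hence so does $C_a(sb)=\Gamma(U(sb),\phi_a)$. Apply Lemma 4.1. ∎

For a formal flat F-manifold with Euler field $E$, take flat coordinates $t$, and let $C_a$ and $U$ be multiplication by $\partial/\partial t_a$ and by $E$. Take $\mu=-\nabla E$, $C_0=0$ and $\phi_0=0$. Then (4.1) holds (compare [DH, (6.4)–(6.5)]). Frobenius manifolds are a special case, so this proves the second assertion of Theorem A.

*Remark.* Both hypotheses of that assertion are needed. Let $g$ be a divergent series. The potential $\frac12t_1^2t_2+g(t_2)$ is semisimple if $g'''(0)\ne0$. The potential $\frac12t_1^2t_4+t_1t_2t_3+g(t_2)$ has the Euler field $t_1\partial_1-t_3\partial_3-2t_4\partial_4$.

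## 5. Quantum cohomology

We may assume that $X$ is connected. Let $\xi$ and $\eta$ be the components of $t\in H_X$ in $H^2$ and in $H^{\ge4}$. For a nef integral class $\ell$, replace each Novikov monomial $Q^d$ by $Q^{\ell\cdot d}$, where $Q$ is now a single variable. By the unit and divisor axioms, the quantum part of the potential becomes
$$F_\ell=\sum_{d\neq0,\ \alpha}N_{d,\alpha}\,Q^{\ell\cdot d}e^{\xi\cdot d}\eta^\alpha,\qquad N_{d,\alpha}=\langle\phi^\alpha\rangle_{0,|\alpha|,d}/\alpha!.$$

Fix a norm on $H_2(X,\mathbb R)$. On effective classes it is comparable to $\omega\cdot d$. If $N_{d,\alpha}\ne0$, the dimension axiom gives
$$\dim X-3+c_1(X)\cdot d=\sum_a\alpha_a\bigl(\tfrac12\deg\phi_a-1\bigr)\ge|\alpha|.\tag{5.1}$$
So $|\alpha|=O(\|d\|)$. Inserting $j$ divisors multiplies an invariant by at most $(c\|d\|)^j\le j!\,e^{c\|d\|}$. Hence (1.1) is equivalent to a bound
$$|N_{d,\alpha}|\le c^{\|d\|}.\tag{5.2}$$

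**Lemma 5.1.** *Suppose that either*

(a) *$\ell$ is ample and $t^\circ\in H_X$ is arbitrary, or*

(b) *$\pi:X\to X_0$ is a projective bundle or a blow-up with connected smooth centre, $\ell$ is the pull-back of an ample class, and $t^\circ=0$.*

*Then $X$ is convergent if and only if the specialised quantum product converges as a power series in $(Q,t-t^\circ)$.*

*Proof.* Up to constants, the structure constants are the third $t$-derivatives of $F_\ell$. Also $(Q\partial_Q)^3F_\ell=\partial_\ell^3F_\ell$. So the product converges if and only if $F_\ell$ does.

(a) The coefficient of $Q^m$ is a polynomial of degree $O(m)$ in $\eta$ and the $e^{\pm\xi_i}$. Convergence means that it is bounded by $c^m$ on a neighbourhood of $t^\circ$. By (P), this is equivalent to (5.2).

(b) The kernel of $\pi_*$ on $H_2(X,\mathbb R)$ is spanned by a line in a fibre, on which $c_1(X)$ is positive. So for $N_{d,\alpha}\ne0$, equation (5.1) gives
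$$\|d\|=O\bigl(\|\pi_*d\|+|c_1(X)\cdot d|\bigr)=O(\ell\cdot d+|\alpha|+1).$$
Conversely, $\ell\cdot d+|\alpha|+1=O(\|d\|)$. The coefficient of $Q^m\eta^\alpha$ is thus a Laurent polynomial in the $e^{\xi_i}$ of degree $O(m+|\alpha|+1)$. Convergence means that it is bounded by $c^{m+|\alpha|+1}$ near $\xi=0$. By (P), this is again equivalent to (5.2). ∎

With $\phi_0=\ell$, the quantum connection is
$$D_a+z^{-1}(\phi_a\star)\quad(0\le a\le n),\qquad z\partial_z-z^{-1}(E\star)+\mu,\tag{5.3}$$
where $E$ is the Euler field and $\mu=\frac12(\deg-\dim X)$. Its flatness gives (4.1), with $e=1$, $C_a=\phi_a\star$ and $U=E\star$.

*Proof of Theorem A.* Before specialisation, the discriminant of the trace form of the quantum product has the form $\sum_dQ^de^{\xi\cdot d}\Delta_d(\eta)$. It is nonzero by hypothesis. The functions $e^{\xi\cdot d}$ are linearly independent, so it stays nonzero after specialising with $\ell=\omega$. The specialised product is therefore generically semisimple. Apply Theorem 4.2 and Lemma 5.1(a). ∎

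## 6. Blow-ups and projective bundles

The *Borel transform* of $\sum a_jz^j$ is $\sum a_j\zeta^j/j!$. A series is *Gevrey-1* if its Borel transform converges.

The next result is our analogue of [DH, Theorem 5.6]. The estimate uses Nagumo's norms, as in the theory of Fuchsian partial differential equations.

**Proposition 6.1.** *Let $C,\tilde C\in M_n(\mathbb C[[s]])$ and $\Psi\in GL_n(\mathbb C[[s,z]])$ satisfy*
$$z\theta\Psi+C\Psi=\Psi\tilde C.\tag{6.1}$$
*Suppose that $C$ converges, $C(0)$ is nilpotent, and $\Psi(0,z)$ is Gevrey-1. Then the Borel transform of $\Psi$ converges in $(s,\zeta)$.*

*Proof.* After a constant change of basis, $\Psi(0,0)=1$ and $C(0)=\tilde C(0)=N$. Choose $L\ge1$ with $(\operatorname{ad}N)^L=0$. In this proof, $C_d$, $\tilde C_d$ and $\psi_d(\zeta)$ denote the coefficients of $s^d$ in $C$, $\tilde C$ and the Borel transform of $\Psi$.

The terms of positive order in $z$ in (6.1) give, for $d\ge1$,
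$$(d+\operatorname{ad}N\,\partial_\zeta)\psi_d=-\partial_\zeta\sum_{j=1}^d(C_j\psi_{d-j}-\psi_{d-j}\tilde C_j).$$
Equivalently,
$$\psi_d=T_d\sum_{j=1}^d(C_j\psi_{d-j}-\psi_{d-j}\tilde C_j),\qquad T_d=\sum_{i=1}^L\Bigl(-\frac1d\Bigr)^i(\operatorname{ad}N)^{i-1}\partial_\zeta^i.\tag{6.2}$$
The terms of order zero give
$$\tilde C_d=C_d+[N,\psi_d(0)]+\sum_{j=1}^{d-1}\bigl(C_j\psi_{d-j}(0)-\psi_{d-j}(0)\tilde C_j\bigr).\tag{6.3}$$

The function $\psi_0$ is holomorphic near some closed disc $|\zeta|\le\rho$. By (6.2), so is every $\psi_d$. Fix a submultiplicative matrix norm and put
$$\|f\|_p=\sup_{|\zeta|<\rho}(1-|\zeta|/\rho)^p|f(\zeta)|.$$
These norms decrease with $p$ and dominate $|f(0)|$. Cauchy's inequality with radius $(\rho-|\zeta|)/(p+1)$ gives $\|f'\|_{p+1}\le3(p+1)\rho^{-1}\|f\|_p$. Hence
$$\|T_df\|_{Ld}\le A\|f\|_{L(d-1)},$$
with $A$ independent of $d$.

Put $c_d=|C_d|$, $y_d=|\tilde C_d|$, $x_d=\|\psi_d\|_{Ld}$ and $S_d=\sum_{j=1}^{d-1}(c_j+y_j)x_{d-j}$. The first $L$ derivatives of $\psi_0$ are bounded, so the term $j=d$ in (6.2) gains a factor $1/d$. After enlarging $A$, equations (6.2) and (6.3) give
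$$x_d\le AS_d+\frac Ad(c_d+y_d),\qquad y_d\le c_d+2|N|x_d+S_d.$$
For $d\ge4A|N|$ these imply $y_d\le3c_d+(4A|N|+2)S_d$. Therefore $m_d=c_d+x_d+y_d$ satisfies
$$m_d\le g_d+A'\sum_{j=1}^{d-1}m_jm_{d-j}\qquad(d\ge1)$$
for some constant $A'$ and some convergent series $g=\sum_{d\ge1} g_ds^d$ with $g_d\ge0$. So $\sum m_ds^d$ is majorised by the holomorphic solution of $W=g+A'W^2$ with $W(0)=0$. Finally, $|\psi_d(\zeta)|\le2^{Ld}x_d$ for $|\zeta|\le\rho/2$. ∎

### The formal decomposition

Blowing up one component at a time, we may assume that $Z$ is connected. Consider either of the following situations, with $r\ge2$:

- $\pi:\tilde X\to X$ is the blow-up along $Z$, of codimension $r$, and $X'$ is the disjoint union of $X$ and $r-1$ copies of $Z$.
- $\pi:\tilde X=\mathbb P(V)\to X$, with $V$ of rank $r$, and $X'$ is the disjoint union of $r$ copies of $X$. We twist $V$ so that $V^\vee$ is globally generated.

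Use $\ell=\pi^*\omega$ on $\tilde X$. On $X'$ use the pull-back $\omega'$ of $\omega$, which is ample.

**Decomposition theorem** (Iritani [I2, Theorems 1.1 and 5.18]; Iritani–Koto [IK, Theorem 1.7]). *There is $f(Q,t)\in H_{X'}[[Q,t]]$, with $t\in H_{\tilde X}$, such that $\partial f/\partial t$ is invertible at the origin and the following holds. The connection (5.3) of $\tilde X$ is isomorphic over $\mathbb C[[Q,t,z]]$ to the pull-back of that of $X'$ by $(Q,t)\mapsto(Q,f)$.*

The cited theorems are stated over graded completions with one more invertible variable, a root of the Novikov variable of a line in a fibre. It has positive degree, so every coefficient is a Laurent polynomial in it. We have set it equal to $1$, specialised $Q^d$ to $Q^{\omega\cdot d}$, and restricted to even classes.

### Proof of Theorem B

Let $\Psi$ be the isomorphism above and let $t^\circ=f(0,0)$.

**The initial value is Gevrey-1.** Let $\tilde M$ and $M'$ be the connections in the $z$-direction at the two base points. Both are defined over $\mathbb C(z)$.

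At $Q=0$ the product of $X'$ is the cup product. So $M'$ is a direct sum of connections
$$z\partial_z-z^{-1}(u_j+N_j)+\mu_j,$$
where $u_j\in\mathbb C$ and $N_j$ raises the cohomological degree. Conjugation by $z^{\deg/2}$ removes the pole of $N_j/z$. Each summand is thus a regular connection twisted by $e^{-u_j/z}$.

Since $\tilde M\cong M'$ over $\mathbb C((z))$, both $\operatorname{Hom}(\tilde M,M')$ and $\operatorname{Hom}(M',\tilde M)$ have slopes in $\{0,1\}$. By Ramis's theorem [R], formal power series solutions of a meromorphic linear system with these slopes are Gevrey-1. So $\Psi(0,0,z)$ and its inverse are Gevrey-1.

**Transfer of convergence.** Suppose that one of $\tilde X$ and $X'$ is convergent. Rename its coordinates, centred at the base point, as $(Q,t)$. By Lemma 5.1, its matrices $C_a$ in (5.3) converge.

Write the coordinates of the other variety as $g(Q,t)$. Its pulled-back matrices are
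$$\tilde C_0=(\ell+D_0g)\star_g,\qquad \tilde C_a=(D_ag)\star_g\quad(a\ge1).$$
After replacing $\Psi$ by its inverse if necessary, $zD_a\Psi+C_a\Psi=\Psi\tilde C_a$. The matrix $C_0(0,0)$ is conjugate to cup product with $\omega'$, so it is nilpotent.

On each line $(Q,t)=sb$, apply Proposition 6.1 with $C=C_0+\sum_{a\ge1}t_aC_a$. By Lemma 4.1, the Borel transform of $\Psi$ converges in $(Q,t,\zeta)$. In particular $\Psi_0=\Psi|_{z=0}$ converges, and so do the matrices $\tilde C_a=\Psi_0^{-1}C_a\Psi_0$.

Applying these matrices to the unit shows that all $D_ag$ converge. Hence $g$ converges, and $(Q,t)\mapsto(Q,g)$ is a local biholomorphism. The vectors $D_1g,\dots,D_ng$ form a holomorphic frame, so the quantum product of the other variety converges at its base point. By Lemma 5.1, that variety is convergent. ∎

The proof also shows that, in the convergent case, the specialised $f$ and $\Psi$ are holomorphic in the parameters, with $\Psi$ Gevrey-1 in $z$. Such analyticity was anticipated in [I2, §1.1] and [IK, §1.2].

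### Proof of Theorem C

Points and curves of positive genus contain no rational curves, so they are convergent. Projective spaces and geometrically ruled surfaces are convergent by Theorem B. For a surface with nef canonical class, (5.1) forces all $N_{d,\alpha}$ to vanish. Every surface is obtained from one of these by blowing up points. So all smooth projective varieties of dimension at most two are convergent.

By weak factorisation [AKMW, Theorem 0.1.1], birational smooth projective varieties are joined by blow-ups and blow-downs of smooth projective varieties along smooth centres. In dimension at most four, the nontrivial centres have dimension at most two. Theorem B now gives birational invariance, and hence convergence for rational varieties.

The Fermat cubic fourfold contains two disjoint planes, so it is rational. Every smooth cubic fourfold is a polarised deformation of it, and (1.1) is invariant under polarised deformation. ∎
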